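\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{asmp}{Assumption}
\newtheorem{rem}{Remark}
\newfloat{procedure}{htb}{lop}
\floatname{procedure}{Procedure}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Optimal Variance Reduction with a Learned Preconditioner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Variance reduction methods minimize an average of $n$ convex functions in $d$ variables, and a good preconditioner can make them much faster. Their usual guarantees require that the preconditioner is known and that it controls the curvature of each summand. We remove both requirements. Let $\kappa_*$ be the smallest condition number that the \emph{average} has under any fixed preconditioner. We propose a method that learns its own preconditioner and sampling weights, and reaches accuracy $\varepsilon$ with $\tO\big((n+d+\sqrt{nd\kappa_*})\ln\frac1\varepsilon\big)$ component gradients. The Euclidean condition number enters only through logarithms. For $n\ge d$ and $\kappa_*\le n$, we prove that the dependence on $n$, $d$ and $\kappa_*$ is optimal up to logarithmic factors, even among methods that are given the best preconditioner and may query component Hessians. A nonsmooth convex regularizer is allowed.
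\end{abstract}

\section{Introduction}
Many learning problems ask for the minimizer $x^*$ of a regularized empirical risk
\begin{equation}\label{eq:obj}
F(x)=f(x)+\psi(x)=\frac1n\sum_{i=1}^n f_i(x)+\psi(x),\qquad x\in\R^d .
\end{equation}
Here each $f_i$ is convex, the average $f$ is smooth and strongly convex, and $\psi$ is a known convex function such as an $\ell_1$ penalty. The condition number of $f$ is often huge only because the coordinates are badly chosen. Liu, Feng and Yin \cite{LFY} accelerated SVRG and Katyusha X with a fixed preconditioner supplied by the user, and asked how to choose one in general. We study the underlying complexity question: how many component gradients are needed when all we know is that a good preconditioner for $f$ exists?

\subsection{Related Work}
SVRG \cite{JZ} needs $\cO((n+\bar\kappa)\ln\frac1\varepsilon)$ component gradients, and Katyusha \cite{AZ} needs $\cO((n+\sqrt{n\bar\kappa})\ln\frac1\varepsilon)$. With importance sampling, $\bar\kappa$ is the mean smoothness constant of the $f_i$ divided by the strong convexity constant of $f$. The second rate is essentially optimal when $d$ is very large \cite{WS}. However, $\bar\kappa$ can be $n$ times the condition number of $f$, in every system of coordinates (Section \ref{sec:ex}). In terms of $\kappa_*$, these methods thus guarantee $\cO(n\sqrt{\kappa_*}\ln\frac1\varepsilon)$ even with the best preconditioner, which is the cost of accelerated full gradient descent.

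Preconditioners can be computed from the data when the $f_i$ are losses of linear predictors. Sketching \cite{GOS} and leverage scores \cite{AKK} then give fast algorithms, but both rely on the data matrix. For general $f_i$, stochastic quasi-Newton methods \cite{MNJ,GGR} converge linearly, at proven rates that depend polynomially on the Euclidean condition number. The methods in \cite{Der,FRZU} use subsampled Hessians and have fast rates near the solution or on quadratics. Their global rates involve regularity constants of the individual $f_i$.

Another approach learns the preconditioner by online optimization \cite{JJM,ZGYU}, again with constants that depend on the original coordinates. Cutting-plane methods avoid condition numbers and use $\tO(nd\ln\frac1\varepsilon)$ component gradients. This has been improved when each $f_i$ depends on few coordinates \cite{DJLPY}.

We use several earlier ideas. The outer iteration combines the negative momentum of \cite{AZ} with optimistic online learning, as in \cite{JRGS}. Sampling weights are obtained from random probes for sums of norms in \cite{JLLS}, and Nystr\"om approximations serve as preconditioners in \cite{FRZU}. Our lower bound adapts the wall construction of \cite{BJLLS} and assigns the links of a chain to random components, as is done in \cite{ZCLZ}.

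\subsection{Our Contributions}
\begin{enumerate}
\item We give a method that solves \eqref{eq:obj} with $\tO((n+d+\sqrt{nd\kappa_*})\ln\frac1\varepsilon)$ oracle calls from any starting point, without being given a preconditioner. When $n\ge d$, this improves on optimally preconditioned accelerated gradient descent by the factor $\min\{\sqrt{n/d},\sqrt{\kappa_*}\}$, up to logarithms. When $n\ge d\kappa_*$, each halving of the error takes polylogarithmically many passes.
\item We prove that $\Omega\big(n+\sqrt{nd\min\{\kappa_*,n\}/\ln n}\big)$ calls are necessary when $n\ge d$. For $\kappa_*\le n$, this determines the complexity up to logarithms. In this range, neither knowing the best preconditioner nor querying Hessians helps by more than a polylogarithmic factor.
\item The method rests on two tools. Gaussian probes at the snapshot certify the variance bound that acceleration needs, with no global smoothness constants for the $f_i$. A randomized bisection then locates the curvature behind a large probe and turns it into a preconditioner update at polylogarithmic expected cost.
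\end{enumerate}

\section{Preliminaries and Assumptions}
We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|x\|_M^2=x^TMx$ for $M\succ0$. Let $F^*=F(x^*)$, and let $\Delta$ be the value of $F-F^*$ at the starting point.

\begin{defn}
The \emph{optimal condition number} of $f$ is
\[
\kappa_*=\min\{\kappa:\ \text{some }M\succ0\text{ satisfies }M/\kappa\preceq\nabla^2f(x)\preceq M\text{ for all }x\}.
\]
\end{defn}

\begin{defn}
An \emph{oracle call} at $(i,x)$, where $x\in\R^d$, returns $f_i(x)$ and $\nabla f_i(x)$. The \emph{gradient complexity} of a method is its number of oracle calls.
\end{defn}

The number $\kappa_*$ is invariant under affine changes of variables. It does not depend on how $f$ is split into summands.

\begin{asmp}\label{as}
In \eqref{eq:obj},
\begin{enumerate}
\item each $f_i:\R^d\to\R$ is convex and has a $\Gamma$-Lipschitz Hessian;
\item $\sigma I\preceq\nabla^2f\preceq LI$, where $\sigma>0$;
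\item $\psi$ is proper, closed and convex, and is finite at the starting point.
\end{enumerate}
\end{asmp}

\begin{rem}
The bounds $\sigma,L,\Gamma$ are known to the algorithm but may be very crude. Put $K=L/\sigma\ge\kappa_*$. The symbol $\tO$ hides a fixed power of $\ln(n+d+K+\Gamma\sqrt{\Delta/\sigma^3})$, and this is the only way in which $K$ and $\Gamma$ affect our bounds.
\end{rem}

\section{Proposed Algorithms}\label{sec:alg}
The method runs in stages, each of which halves the expected error. A stage consists of epochs, and each epoch has a snapshot $\tx$. At a snapshot, define the nonnegative convex functions
\[
h_i(v)=f_i(\tx+v)-f_i(\tx)-\ip{\nabla f_i(\tx)}{v}.
\]
We maintain a preconditioner $N$ and proceed as follows.
\begin{enumerate}
\item A convex function that is small at most points drawn from $\cN(0,N^{-1})$ is small on a whole ellipsoid. A few values of $h_i$ therefore give a weight $s_i$ that can replace the smoothness constant of $f_i$ during the epoch.
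\item If the mean of the $s_i$ is $\cO(d)$, the epoch is run. Otherwise we add sampled curvature to $N$. Suppose that $\nabla^2f\preceq M$. In expectation, one update adds only $\tO(1/d)M$ to $N$, while it raises $\ln\det N$ by $1/\tO(1)$. So there are $\tO(d)$ updates, and $\E N\preceq\tO(1)M$ at the end, although $M$ is unknown.
\end{enumerate}

A stage starting at $x_0$ first computes the proximal gradient step $x_0^+=\mathrm{prox}_{\psi/L}(x_0-\nabla f(x_0)/L)$ and the radius $R=K\|x_0^+-x_0\|$. This step is a contraction with factor $1-1/K$ and fixed point $x^*$, so
\begin{equation}\label{eq:R}
\|x_0-x^*\|\le R\le 2K\|x_0-x^*\|.
\end{equation}
If $R=0$, we stop. Otherwise we rescale $x$ and $F$ so that $R=\sigma=1$, and write $\Gamma$ for the rescaled constant $\Gamma R/\sigma$. By convexity of the components, we then have
\[
I\preceq\nabla^2f\preceq KI,\qquad 0\preceq\nabla^2f_i\preceq nKI .
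\]
Given $\kappa\in[\kappa_*,K]$, the parameters of the stage are
\begin{gather*}
\delta=(n+d+K+\Gamma)^{-C_0},\quad \ell=\lceil\ln(1/\delta)\rceil,\quad m=32\ell,\quad\beta=3+9\sqrt\ell,\quad\rho_j=\delta\beta^j,\\
\bar s=2ndK,\quad \eta=\frac{n}{512\beta^2d},\quad U=\lceil C_1d\ell^6\rceil,\quad T=\big\lceil C_2\ell^4\big(1+\sqrt{d\kappa/n}\big)\big\rceil .
\end{gather*}
The absolute constants $C_1$, $C_2$ and $C_0$ are chosen large, in this order. In particular, $\delta$ times any fixed monomial in $n,d,K,\ell$ is as small as we wish.

\begin{algorithm}[H]
\caption{One stage of Katyusha with a learned preconditioner}\label{alg}
\textbf{Input:} $x_0$ and the parameters above.\quad\textbf{Output:} the start of the next stage.
\begin{algorithmic}[1]
\STATE $\tx\leftarrow x_0$, $N\leftarrow I$, $y\leftarrow0$, $\alpha\leftarrow0$;
\FOR{$k=1,\dots,T$}
\STATE $g\leftarrow\nabla f(\tx)$, $(N,s)\leftarrow\textsc{Refresh}(\tx,N)$, $p_i\leftarrow s_i/\sum_js_j$, $a\leftarrow(k+2)/n$;
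\FOR{$t=1,\dots,n$}
\STATE $\alpha\leftarrow\alpha+a$;
\STATE $z_t\leftarrow\argmin_{\|z-x_0\|\le1}\{\alpha\psi(z)+\ip{y+ag}{z}+\frac1{2\eta}\|z-x_0\|_N^2\}$;
\STATE $w_t\leftarrow\frac{k+1}{k+3}\tx+\frac2{k+3}z_t$;
\STATE draw $i\sim p$, set $r_t\leftarrow\frac{\nabla f_i(w_t)-\nabla f_i(\tx)}{np_i}$ and $y\leftarrow y+a(g+r_t)$;
\ENDFOR
\STATE $\tx\leftarrow\frac1n\sum_{t=1}^nw_t$;
\ENDFOR
\RETURN whichever of $x_0,\tx$ has the smaller value of $F$.
\end{algorithmic}
\end{algorithm}

The weights come from the routine $\textsc{Probe}(h,N)$. It draws independent $G_1,\dots,G_m\sim\cN(0,N^{-1})$ and returns
\[
\max_{0\le j\le2\ell}\ \max_{1\le l\le m}\ h(\rho_jG_l)/\rho_j^2,\quad\text{clipped to the interval }[1,\bar s].
\]
We cannot afford to probe all components after every update of $N$. Procedure \ref{pro:refresh} therefore uses a small sample to decide whether the current weights still reflect real curvature. Every random draw below is fresh.

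\begin{procedure}[H]
\caption{$\textsc{Refresh}(\tx,N)$}\label{pro:refresh}
\begin{algorithmic}[1]
\STATE $s_i\leftarrow\bar s$ for all $i$;
\FOR{$3\ell$ rounds}
\STATE $s_i\leftarrow\min\{s_i,\textsc{Probe}(h_i,N)\}$ for all $i$; $S\leftarrow\frac1n\sum_is_i$; $p_i\leftarrow s_i/(nS)$;
\STATE \textbf{if} $S\le16d$ \textbf{then return} $(N,s)$;
\WHILE{fewer than $U$ updates have been made in this stage}
\STATE \emph{test:} draw $i_1,\dots,i_m\sim p$, and leave the while loop if $\frac1m\sum_l\min\{1,\textsc{Probe}(h_{i_l},N)/s_{i_l}\}<\frac38$;
\STATE \emph{update:} draw $i\sim p$ and set $N\leftarrow N+\textsc{Sketch}(h_i,N)/s_i$;
\ENDWHILE
\ENDFOR
\RETURN $(N,s)$.
\end{algorithmic}
\end{procedure}

The curvature of $h_i$ may be concentrated in a thin region that a random point misses. Procedure \ref{pro:sketch} finds it by bisection along a random segment.

\begin{procedure}[H]
\caption{$\textsc{Sketch}(h,N)$}\label{pro:sketch}
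\begin{algorithmic}[1]
\STATE draw $j$ uniformly from $\{0,\dots,4\ell\}$ and $G,G'\sim\cN(0,N^{-1})$; put $v(t)=\rho_j(G+tG')$;
\STATE for $J=[t_0,t_1]$, define $c(J)=\rho_j^{-1}\ip{\nabla h(v(t_1))-\nabla h(v(t_0))}{G'}+\delta|J|\|G'\|^2$;
\STATE $J\leftarrow[0,1]$; while $\Gamma\rho_j\|G'\||J|>\delta$, replace $J$ by one of its halves, with probabilities proportional to $c$;
\STATE draw $t$ uniformly from $J$, and put $\pi(t)=c(J)/(|J|\,c([0,1]))$;
\STATE draw a power of two $q\in[1,d]$ with probability proportional to $1/q$;
\STATE draw $V\in\R^{d\times q}$ with independent $\cN(0,N^{-1})$ columns;
\STATE with $H=\nabla^2h(v(t))+\delta I$ and $B_0=HV(V^THV)^{-1}V^TH$, compute $B$ such that $B_0\preceq B\preceq B_0+2\delta I$;
\RETURN $Z=qB/\pi(t)$.
\end{algorithmic}
\end{procedure}

\begin{rem}\label{rem:impl}
\begin{enumerate}
\item Line 7 of Procedure \ref{pro:sketch} needs $q+1$ gradients of $h$ and no Hessian. Let $Q$ be an orthonormal basis of the range of $V$, and $Y=HQ$. Then $B_0=Y(Q^TY)^{-1}Y^T$, with $Q^TY\succeq\delta I$ and $\|Y\|\le nK+1$. Forward differences with step $\delta^{\cO(1)}$ thus give a symmetric matrix within $\delta$ of $B_0$. Adding $\delta I$ gives $B$.
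\item We count oracle calls only. The other work consists of dense linear algebra and the preconditioned proximal step in line 6 of Algorithm \ref{alg}, which involves no $f_i$.
\end{enumerate}
\end{rem}

\section{Main Theory}
We first analyze the three subroutines, then bound the gradient complexity, and finally show that the bound is optimal. The proofs are in the appendices. In the lemmas, the stage is rescaled as above, $h$ is one of the $h_i$, and $N\succeq I$.

Call a number $s$ \emph{valid} for $(h,N)$ if
\begin{equation}\label{eq:valid}
\|\nabla h(v)\|_{N^{-1}}^2\le16\beta^2s\,\big(\ip{\nabla h(v)}{v}-h(v)+\delta\big)\qquad\text{whenever }\|v\|\le2 .
\end{equation}
A valid number stays valid when $N$ increases. For $G\sim\cN(0,N^{-1})$, define the quantiles
\[
b_j=\min\{b'\ge0:\ \Pr(h(\rho_jG)\le b'\rho_j^2)\ge3/4\},\qquad b(h,N)=\max_{0\le j\le2\ell+1}b_j .
\]

\begin{lem}\label{lem:probe}
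The number $\bar s$ is valid. Except with probability $(2\ell+1)(m+1)\delta$, the output of $\textsc{Probe}(h,N)$ is valid and is at most $\max\{1,\beta^2b(h,N)\}$.
\end{lem}

The next lemma says that a sketch is small on average, but increases the determinant whenever the probes are large.

\begin{lem}\label{lem:sketch}
Computing $Z=\textsc{Sketch}(h,N)$ takes $\cO(\ell^2)$ oracle calls in expectation, and $0\preceq Z\preceq\delta^{-2}I$. Moreover:
\begin{enumerate}
\item $\E Z\preceq\ell\,(\int\nabla^2h\,d\nu_N+I)$, where the probability measure $\nu_N$ does not depend on $h$.
\item There is an absolute constant $c_0>0$ such that, if $b(h,N)\ge\beta^{-2}$, then for every $s>0$,
\[
\E\ln\det(I+N^{-1}Z/s)\ge c_0\ell^{-4}\min\{1,b(h,N)/s\}.
\]
\end{enumerate}
\end{lem}

Say that a call of \textsc{Refresh} \emph{succeeds} if all returned weights are valid and their mean is at most $16d$.

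\begin{lem}\label{lem:refresh}
The $T$ calls of \textsc{Refresh} in a stage use $\tO(nT+d)$ oracle calls in expectation. They all succeed with probability at least $7/8$. For every fixed $M$ with $\nabla^2f\preceq M$ everywhere, the last preconditioner satisfies $\E N\preceq\cO(\ell^7)M$.
\end{lem}

\begin{thm}\label{thm:upper}
Let Assumption \ref{as} hold, let $\kappa\in[\kappa_*,K]$, and let $0<\varepsilon\le\Delta/2$. After $\lceil\log_2(\Delta/\varepsilon)\rceil$ stages of Algorithm \ref{alg}, the output $\hat x$ satisfies $\E F(\hat x)-F^*\le\varepsilon$. The expected gradient complexity is
\[
\tO\Big(\big(n+d+\sqrt{nd\kappa}\big)\ln\frac\Delta\varepsilon\Big).
\]
\end{thm}

\begin{rem}\label{rem:ext}
\begin{enumerate}
\item It is not necessary to know $\kappa_*$. In the original units, the proximal gradient inequality and \eqref{eq:R} give $F(x_0^+)-F^*\le LR^2/2\le4K^3(F(x_0)-F^*)$. So $LR^2/2$ is a computable error bound. One can try $\kappa=1,2,4,\dots$ with target accuracy $\varepsilon/(16K^3)$ until this bound is at most $\varepsilon$. Each guess $\kappa\ge\kappa_*$ passes with probability at least $3/4$.
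\item The proof uses $\nabla^2f\succeq M/\kappa$ only through the growth condition $\|x-x^*\|_M^2\le2\kappa(F(x)-F^*)$ on the initial sublevel set. This condition and $\nabla^2f\preceq M$ can therefore replace $\kappa\ge\kappa_*$.
\end{enumerate}
\end{rem}

We now turn to the lower bound. In its instances the identity is already a preconditioner with condition number at most $\kappa$.

\begin{thm}\label{thm:lower}
Let $n\ge d\ge2$ and $\kappa\ge1$. Consider the instances satisfying Assumption \ref{as} with $\psi=0$, starting point $0$, $K\le\min\{\kappa,n\}$ and $\Gamma\sqrt{\Delta/\sigma^3}\le n^{C}$, where $C$ is a large absolute constant. Suppose that a randomized algorithm makes at most $Q$ oracle calls and, on each instance, returns $\hat x$ with $F(\hat x)-F^*\le\Delta/10$ with probability at least $2/3$. Then
\[
Q=\Omega\Big(n+\sqrt{nd\min\{\kappa,n\}/\ln n}\Big).
\]
This remains true if each call also returns $\nabla^2f_i(x)$.
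\end{thm}

By Markov's inequality, Theorem \ref{thm:upper} gives an algorithm of the kind in Theorem \ref{thm:lower}. Hence, for $n\ge d$ and $\kappa_*\le n$, the worst-case cost of reducing the error by a factor of ten is
\[
\widetilde\Theta\big(n+\sqrt{nd\kappa_*}\big).
\]

\section{Examples}\label{sec:ex}
We illustrate the bounds on two families. We have not run numerical experiments.

\subsection{Lasso and Logistic Regression}
For Lasso with an $\ell_2$ term, $f$ is quadratic and $\kappa_*=1$. For logistic regression with data matrix $A$ and the term $\lambda\|x\|^2$ in $f$, take $M=\frac1{4n}A^TA+2\lambda I$. Then $\nabla^2f\preceq M$ everywhere. If $\|Ax\|_\infty\le B$ on the initial sublevel set, then $\nabla^2f\succeq e^{-B}M$ there, and Remark \ref{rem:ext} applies with $\kappa=e^B$. For these models one could build $M$ from the data, as in \cite{LFY}. Algorithm \ref{alg} does not use this structure.

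\subsection{Components with Localized Curvature}
Let $\chi$ be smooth and supported in $(-\frac12,\frac12)$, with $0\le\chi\le\chi(0)=1$. Choose $\phi_i$ with $\phi_i''(t)=1+n(\kappa-1)\chi(t-i)$, where $\kappa\ge2$. For an unknown invertible $A$, put $f_i(x)=\sum_{j=1}^d\phi_i((Ax)_j)$. Then $A^TA\preceq\nabla^2f\preceq\kappa A^TA$, so $\kappa_*\le\kappa$.

On the other hand, $\nabla^2f=A^TA$ at some points, and each $\nabla^2f_i$ equals $(1+n(\kappa-1))A^TA$ at others. Thus $\bar\kappa\ge n(\kappa-1)$ under every preconditioner. The bound for Katyusha is then at least of order $n\sqrt\kappa$, while Theorem \ref{thm:upper} gives $\tO(n+d+\sqrt{nd\kappa})$.

\section{Conclusions and Future Work}
For convex finite sums with $n\ge d$ and $\kappa_*\le n$, we have determined the gradient complexity up to logarithmic factors. The optimal rate is attained by a method that learns its preconditioner and sampling weights from oracle calls.

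Three questions are not settled here. (a) What is the complexity when $n<d$ or $\kappa_*>n$? Theorem \ref{thm:upper} holds there, but we do not prove it optimal. (b) Is there an analogue for the nonconvex components allowed in \cite{LFY}? Our probes need each $f_i$ to be convex on all of $\R^d$. (c) Can the large logarithmic factors be reduced, and the proximal steps be solved inexactly as in \cite{LFY}, so that the method also has a competitive running time?

\begin{thebibliography}{99}\small
\bibitem{AKK} N. Agarwal, S. Kakade, R. Kidambi, Y. T. Lee, P. Netrapalli, A. Sidford. Leverage score sampling for faster accelerated regression and ERM. ALT, 2020.
\bibitem{AZ} Z. Allen-Zhu. Katyusha: the first direct acceleration of stochastic gradient methods. STOC, 2017.
\bibitem{Bor} C. Borell. The Brunn--Minkowski inequality in Gauss space. Invent. Math. 30, 1975.
\bibitem{BJLLS} S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li, A. Sidford. Complexity of highly parallel non-smooth convex optimization. NeurIPS, 2019.
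\bibitem{Der} M. Derezi\'nski. Stochastic variance-reduced Newton: accelerating finite-sum minimization with large batches. arXiv:2206.02702.
\bibitem{DJLPY} S. Dong, H. Jiang, Y. T. Lee, S. Padmanabhan, G. Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. NeurIPS, 2022.
\bibitem{FRZU} Z. Frangella, P. Rathore, S. Zhao, M. Udell. PROMISE: preconditioned stochastic optimization methods by incorporating scalable curvature estimates. arXiv:2309.02014.
\bibitem{GOS} A. Gonen, F. Orabona, S. Shalev-Shwartz. Solving ridge regression using sketched preconditioned SVRG. ICML, 2016.
\bibitem{GGR} R. Gower, D. Goldfarb, P. Richt\'arik. Stochastic block BFGS: squeezing more curvature out of data. ICML, 2016.
\bibitem{JLLS} A. Jambulapati, J. R. Lee, Y. P. Liu, A. Sidford. Sparsifying sums of norms. FOCS, 2023.
\bibitem{JJM} R. Jiang, Q. Jin, A. Mokhtari. Online learning guided curvature approximation: a quasi-Newton method with global non-asymptotic superlinear convergence. COLT, 2023.
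\bibitem{JZ} R. Johnson, T. Zhang. Accelerating stochastic gradient descent using predictive variance reduction. NIPS, 2013.
\bibitem{JRGS} P. Joulani, A. Raj, A. Gy\"orgy, C. Szepesv\'ari. A simpler approach to accelerated optimization: iterative averaging meets optimism. ICML, 2020.
\bibitem{LFY} Y. Liu, F. Feng, W. Yin. Acceleration of SVRG and Katyusha X by inexact preconditioning. ICML, 2019.
\bibitem{MNJ} P. Moritz, R. Nishihara, M. Jordan. A linearly-convergent stochastic L-BFGS algorithm. AISTATS, 2016.
\bibitem{WS} B. Woodworth, N. Srebro. Tight complexity bounds for optimizing composite objectives. NIPS, 2016.
\bibitem{ZGYU} W. Zhang, W. Gao, Y. Ye, M. Udell. Stochastic gradient methods with online scaling. arXiv:2609.11751.
\bibitem{ZCLZ} X. Zhang, L. Chen, Z. Li, J. Zhang. Near-optimal second-order convex finite-sum optimization under individual smoothness. arXiv:2610.42040.
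\end{thebibliography}

\appendix
\section{Proof of Lemma \ref{lem:probe}}
We first record three facts about the quantiles.

\begin{lem}\label{lem:quant}
Let $j\ge0$ and $G\sim\cN(0,N^{-1})$. Then:
\begin{enumerate}
\item $b_j\le\bar s$, and $\Pr(h(\rho_jG)\ge b_j\rho_j^2)\ge1/4$;
\item $h(w)\le b_j\rho_j^2$ whenever $\|w\|_N\le\rho_j/2$;
\item $\Pr(h(\lambda\rho_jG)>\beta^2b_{j+1}\rho_j^2)\le\delta$ for each $\lambda\in[0,3]$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $h(v)\le nK\|v\|^2/2$ and $\E\|G\|^2\le d$. Item 1 follows from Markov's inequality and the definition of $b_j$.

The closed convex set $C_j=\{w:h(\rho_jw)\le b_j\rho_j^2\}$ contains $G$ with probability at least $3/4$. Suppose it missed a point of $\mathcal B=\{w:\|w\|_N\le1/2\}$. By separation, it would lie in a halfspace of probability at most $\Pr(\cN(0,1)\le1/2)<3/4$. This contradiction proves item 2.

By convexity, $(\beta/3)C_{j+1}\supseteq C_{j+1}+3\sqrt\ell\,\mathcal B$. Gaussian isoperimetry \cite{Bor} says that the $r$-neighborhood of a set of standard Gaussian measure at least $1/2$ has measure at least $1-e^{-r^2/2}$. Hence $G\in(\beta/3)C_{j+1}$ except with probability $e^{-9\ell/8}\le\delta$. Since $0\in C_{j+1}$, this event implies $\lambda G/\beta\in C_{j+1}$, which gives item 3.
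\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:probe}]
We claim that $s\in[1,\bar s]$ is valid if $s\ge b_j$ for all $j\le2\ell$. Item 2, used with the smallest possible $j$, gives
\[
h(w)\le s\max\{\rho_0^2,4\beta^2\|w\|_N^2\}\le\delta+4\beta^2s\|w\|_N^2\qquad\text{if }\|w\|_N\le\rho_{2\ell}/2 .
\]
Let $\|v\|\le2$, $g=\nabla h(v)$ and $w=N^{-1}g/(8\beta^2s)$. Then $\|w\|_N\le\|g\|\le2nK\le\rho_{2\ell}/2$. By convexity,
\[
\ip gv-h(v)\ge\ip gw-h(w)\ge\frac{\|g\|_{N^{-1}}^2}{16\beta^2s}-\delta .
\]
This proves the claim, and in particular $\bar s$ is valid.

By item 1, the output of \textsc{Probe} is smaller than a given $b_j$, $j\le2\ell$, with probability at most $(3/4)^m\le\delta$. By item 3, each of the $(2\ell+1)m$ sampled ratios exceeds $\beta^2b(h,N)$ with probability at most $\delta$. A union bound finishes the proof.
\end{proof}

\section{Proof of Lemma \ref{lem:sketch}}
We begin with a fixed matrix.

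\begin{lem}\label{lem:nys}
Let $H\succ0$ and $a>0$. Draw $q,V$ and form $B_0$ as in Procedure \ref{pro:sketch}. Then
\[
\E\ln\det(I+qN^{-1}B_0/a)\ge\frac{\min\{1,\tr(N^{-1}H)/a\}}{44\ell^2}.
\]
\end{lem}
\begin{proof}
Replacing $(H,V)$ by $(N^{-1/2}HN^{-1/2},N^{1/2}V)$, we may assume $N=I$. Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $H$, and let $\tau$ be their sum. Then $\tau\le\sum_qq\lambda_q$, where $q$ runs over the at most $\ell$ powers of two in $[1,d]$. Fix $q$ with $q\lambda_q\ge\tau/\ell$. It is drawn with probability at least $1/(2q)$, and we condition on this event. By Minkowski's determinant inequality,
\[
\det\big(I+\tfrac qaB_0\big)=\frac{\det(V^THV+\frac qaV^TH^2V)}{\det(V^THV)}\ge\big(1+\tfrac qae^X\big)^q,\qquad X=\frac1q\ln\frac{\det(V^TH^2V)}{\det(V^THV)}.
\]
Jensen's inequality gives $\E\ln\det(V^THV)\le q\ln\tau$. Also $V^TH^2V\succeq\lambda_q^2V_0^TV_0$ for a standard Gaussian $q\times q$ matrix $V_0$. By Gram--Schmidt, $\det(V_0^TV_0)$ is a product of variables $\chi^2_1,\dots,\chi^2_q$. Concavity gives $\E\ln\chi_i^2\ge\ln i+\E\ln\chi_1^2\ge\ln(i/4)$. Hence $\E X\ge\ln\frac{q\lambda_q^2}{4e\tau}$.

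Since $\ln(1+\frac qae^X)$ is convex in $X$, the conditional expectation of the log-determinant is at least $q\ln(1+\frac{\tau}{11\ell^2a})$. The other values of $q$ contribute nonnegative amounts. Multiply by $1/(2q)$ and use $\ln(1+y)\ge\min\{1,y\}/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sketch}]
Write $A(t)=\nabla^2h(v(t))$ and $\bar c=c([0,1])$. We have $c(J)=\int_JG'^T(A(t)+\delta I)G'\,dt$, so $c$ is additive. Given $(j,G,G')$, the point $t$ therefore has density $\pi$ on $[0,1]$. On each final interval, $A$ varies by at most $\delta$ in norm. Thus
\begin{equation}\label{eq:pi}
\pi(t)\ge G'^TA(t)G'/\bar c,\qquad\pi(t)\ge\delta/(nK+\delta).
\end{equation}
Since $B_0\preceq H$, we have $B\preceq A(t)+3\delta I$, and so $Z\preceq\delta^{-2}I$. The expected number of bisections is $\cO(\ell^2)$, and $\E q\le\ell$. With Remark \ref{rem:impl}, this bounds the cost.

In $\E Z$, the factor $1/\pi(t)$ cancels the density of $t$. This proves item 1, where $\nu_N$ is the law of $v(t)$ for $t$ uniform on $[0,1]$.

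For item 2, put $b=b(h,N)$ and $\tau(t)=\tr(N^{-1}A(t))\le\bar s$. Lemma \ref{lem:nys} with $a=s\pi(t)$ gives
\begin{equation}\label{eq:gain}
\E\ln\det(I+N^{-1}Z/s)\ge\frac1{44\ell^2}\,\E_{j,G,G'}\int_0^1\min\{\pi(t),\tau(t)/s\}\,dt .
\end{equation}
Start at an index attaining $b$, and increase it as long as the next quantile is more than twice the current one. Since $b\ge\beta^{-2}$ and all quantiles are at most $\bar s$, this stops within $\ell$ steps. We obtain $j\le4\ell$ with $b_j\ge b$ and $b_{j+1}\le2b_j$. Fix this $j$ and any $t\in[0,1]$, and write $\rho=\rho_j$. We need three estimates.

First, $v(t)\sim\cN(0,\rho^2(1+t^2)N^{-1})$. Gaussian integration by parts, convexity, Jensen's inequality and item 1 of Lemma \ref{lem:quant} give
\[
\E\tau(t)=\frac{\E\ip{\nabla h(v(t))}{v(t)}}{\rho^2(1+t^2)}\ge\frac{\E h(v(t))}{2\rho^2}\ge\frac{\E h(\rho G)}{2\rho^2}\ge\frac{b_j}8 .
\]

Second, convexity and $h\ge0$ give
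\[
\bar c\le\rho^{-2}\big[h(\rho(G+2G'))+h(\rho(G-G'))\big]+\delta\|G'\|^2 .
\]
The last term exceeds $1$ with probability at most $3d^2\delta^2\le\delta$. Apply item 3 of Lemma \ref{lem:quant} with $\lambda=\sqrt5$ and $\lambda=\sqrt2$. It shows that the event $\mathcal E=\{\bar c\le5\beta^2b_j\}$ has probability at least $1-3\delta$.

Third, let $\mathcal A$ be the event $G'^TA(t)G'\ge\tau(t)/4$. Given $v(t)$, the matrix $A(t)$ is fixed and $G'=\bar G+\xi/\sqrt{1+t^2}$, with $\bar G$ fixed and $\xi\sim\cN(0,N^{-1})$. The variable $\xi^TA(t)\xi$ has mean $\tau(t)$ and second moment at most $3\tau(t)^2$. By the Paley--Zygmund inequality, it is at least $\tau(t)/2$ with probability at least $1/12$. By the symmetry $\xi\mapsto-\xi$, the cross term $\bar G^TA(t)\xi$ is nonnegative on at least half of this event. Hence $\Pr(\mathcal A\mid v(t))\ge1/24$.

Together, these estimates give $\E[\tau(t)\mathbf 1_{\mathcal A\cap\mathcal E}]\ge b_j/192-3\delta\bar s\ge b_j/400$. On $\mathcal A\cap\mathcal E$, \eqref{eq:pi} gives $\pi(t)\ge\tau(t)/(20\beta^2b_j)$. Therefore
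\[
\E_{G,G'}\min\{\pi(t),\tau(t)/s\}\ge\frac{b_j}{400}\min\Big\{\frac1{20\beta^2b_j},\frac1s\Big\}\ge\frac{\min\{1,b/s\}}{8000\beta^2}.
\]
Our index $j$ is drawn with probability $1/(4\ell+1)$, and $\beta^2\le144\ell$. Item 2 now follows from \eqref{eq:gain}.
\end{proof}

\section{Proof of Lemma \ref{lem:refresh}}
\begin{proof}
A stage has at most $3\ell T$ rounds, $U$ updates and $U+3\ell T$ tests. A probe costs $\cO(\ell^2)$ oracle calls. With Lemma \ref{lem:sketch}, this gives the bound on the cost.

Updates occur only when $S>16d$. We have $p_i/s_i=1/(nS)$, and $\nu_N$ is the same for all $i$. Also $M\succeq I$. Conditionally on the past, the expected increment of $N$ in an update is therefore at most
\[
\frac{\ell}{S}\Big(\int\nabla^2f(\tx+v)\,d\nu_N(v)+I\Big)\preceq\frac{\ell}{8d}M .
\]
Summing over at most $U$ updates gives $\E N\preceq\cO(\ell^7)M$.

It remains to bound the probability of failure. At the time of a test, put
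\[
\varphi=\sum_ip_i\,\E\min\{1,\textsc{Probe}(h_i,N)/s_i\},
\]
where the expectation is over the probe only. Say that the test \emph{errs} if it allows an update while $\varphi<1/4$, or ends the loop while $\varphi>1/2$. By Hoeffding's inequality, it errs with probability at most $e^{-m/32}\le\delta$.

Suppose that an update is made with $\varphi\ge1/4$. Let $\mathcal I=\{i:b(h_i,N)\ge\beta^{-2}\}$. By Lemma \ref{lem:probe},
\[
\frac14\le\varphi\le\frac1S+(2\ell+1)(m+1)\delta+\beta^2\sum_{i\in\mathcal I}p_i\min\{1,b(h_i,N)/s_i\}.
\]
The first two terms on the right are each at most $1/16$, so the last sum is at least $1/(8\beta^2)$. By Lemma \ref{lem:sketch}, the update raises $\ln\det N$ by $\Omega(\ell^{-5})$ in conditional expectation. The matrix $N$ never decreases, and $N\preceq(1+U\delta^{-2})I$, so $0\le\ln\det N\le4d\ell$ throughout. The expected number of updates with $\varphi\ge1/4$ is thus $\cO(d\ell^6)$. For large $C_1$, Markov's inequality shows that the limit $U$ is reached without an erring test with probability at most $1/16$.

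If a while loop ends with $\varphi\le1/2$, the value of $S$ in the next round has conditional expectation $\varphi S\le S/2$. By induction and Markov's inequality, a given call uses up all its rounds, with every while loop ending in this way, with probability at most $2^{1-3\ell}\bar s\le\delta$.

A call can fail only if a probe in line 3 is invalid, a test errs, the limit $U$ is reached, or the event of the last paragraph occurs. The total probability is at most $1/16$ plus $\delta$ times a fixed polynomial in $n,d,K,\ell$. For large $C_0$, this is at most $1/8$.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}
Consider one stage, and number all its inner steps consecutively by $t$. Let $a_t,g_t,N_t$ be the values of $a,g,N$ at step $t$.

\begin{lem}\label{lem:regret}
For every $t\ge1$,
\[
\sum_{l\le t}a_l\big[\ip{g_l+r_l}{z_l-x^*}+\psi(z_l)-\psi(x^*)\big]\le\frac{\|x^*-x_0\|_{N_t}^2}{2\eta}+\frac\eta2\sum_{l\le t}a_l^2\|r_l\|_{N_l^{-1}}^2 .
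\]
\end{lem}
\begin{proof}
On the ball $\|z-x_0\|\le1$, which contains $x^*$, define $\Psi_0=0$ and
\[
\Psi_t(z)=\frac1{2\eta}\|z-x_0\|_{N_t}^2+\sum_{l\le t}a_l\big[\ip{g_l+r_l}z+\psi(z)\big].
\]
The point $z_t$ minimizes $\Psi_t(z)-a_t\ip{r_t}z$ on this ball. By strong convexity,
\[
\Psi_t(z)\ge\Psi_t(z_t)+a_t\ip{r_t}{z-z_t}+\frac1{2\eta}\|z-z_t\|_{N_t}^2\ge\Psi_t(z_t)-\frac\eta2a_t^2\|r_t\|_{N_t^{-1}}^2 .
\]
Since the preconditioners increase, $\Psi_t(z_t)\ge\min\Psi_{t-1}+a_t[\ip{g_t+r_t}{z_t}+\psi(z_t)]$. Sum these inequalities over the steps and use $\min\Psi_t\le\Psi_t(x^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Put $A_k=(k+2)(k+3)/2$, so that $A_k-A_{k-1}=k+2$. For a step $t$ in epoch $k$ with snapshot $\tx$, let
\[
D_t=f(\tx)-f(w_t)-\ip{\nabla f(w_t)}{\tx-w_t}.
\]
We have $f(w_t)=f(\tx)-D_t+\ip{\nabla f(w_t)}{w_t-\tx}$ and $f(w_t)\le f(x^*)+\ip{\nabla f(w_t)}{w_t-x^*}$. Add these with weights $A_{k-1}$ and $k+2$. Using $A_kw_t=A_{k-1}\tx+(k+2)z_t$ and the convexity of $\psi$, we get
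\begin{equation}\label{eq:step}
A_k(F(w_t)-F^*)\le A_{k-1}(F(\tx)-F^*-D_t)+(k+2)\big[\ip{\nabla f(w_t)}{z_t-x^*}+\psi(z_t)-\psi(x^*)\big].
\end{equation}

Let $\E_t$ denote expectation over the index drawn at step $t$. Then $\E_t[g_t+r_t]=\nabla f(w_t)$. For $v=w_t-\tx$ we have $\|v\|\le2$, and the mean over $i$ of $\ip{\nabla h_i(v)}v-h_i(v)$ is $D_t$. If \textsc{Refresh} succeeded in epoch $k$, then \eqref{eq:valid} gives
\[
\E_t\|r_t\|_{N_t^{-1}}^2=\frac Sn\sum_i\frac{\|\nabla h_i(v)\|_{N_t^{-1}}^2}{s_i}\le256\beta^2d\,(D_t+\delta).
\]
By the choice of $\eta$,
\begin{equation}\label{eq:var}
\frac\eta2a_t^2\,\E_t\|r_t\|_{N_t^{-1}}^2\le\frac{(k+2)^2}{4n}(D_t+\delta)\le\frac{A_{k-1}}n(D_t+\delta).
\end{equation}

Let $\Delta_k$ be the value of $F(\tx)-F^*$ after epoch $k$, with $\Delta_0=F(x_0)-F^*$. Let $T'\le T$ be the number of epochs before the first failure of \textsc{Refresh}. Average \eqref{eq:step} over each epoch, use the convexity of $F$, sum over $k\le T'$, and apply Lemma \ref{lem:regret}. With $N$ the last preconditioner of the stage, this gives
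\begin{multline*}
A_{T'}\Delta_{T'}\le3\Delta_0+\frac{\|x^*-x_0\|_N^2}{2\eta}\\
+\sum_{k\le T'}\ \sum_{t\text{ in epoch }k}\Big[\frac\eta2a_t^2\|r_t\|_{N_t^{-1}}^2-\frac{A_{k-1}}nD_t+a_t\ip{\nabla f(w_t)-g_t-r_t}{z_t-x^*}\Big].
\end{multline*}
The event $\{k\le T'\}$ is determined before the inner loop of epoch $k$. On this event, \eqref{eq:var} shows that each bracket has conditional expectation at most $A_T\delta/n$.

Choose $M$ with $M/\kappa\preceq\nabla^2f\preceq M$. Then $\|x^*-x_0\|_M^2\le2\kappa\Delta_0$. The vector $x^*-x_0$ is fixed during the stage, so Lemma \ref{lem:refresh} gives
\[
\E[\Delta_T\mathbf 1_{T'=T}]\le\frac{3+\cO(\ell^8)\,d\kappa/n}{A_T}\,\Delta_0+T\delta .
\]
For large $C_2$, the first term is at most $\Delta_0/4$. By \eqref{eq:R}, $\Delta_0\ge1/(8K^2)$, so the second term is at most $\Delta_0/8$. The event $T'<T$ has probability at most $1/8$, and the output never has error above $\Delta_0$. Hence the stage halves the expected error.

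The stage uses $\tO(nT+d)=\tO(n+d+\sqrt{nd\kappa})$ oracle calls in expectation. The error never increases between stages, so $R\le2K\sqrt{2\Delta/\sigma}$ in the original units. This bounds $\ell$ uniformly over the stages, and the theorem follows by iteration.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}
The notation in this appendix is independent of Section \ref{sec:alg}. Put
\[
\theta=10\sqrt{\frac{\ln n}d},\qquad\Lambda=\frac1{64\theta^2n},\qquad k=\Big\lfloor\frac14\sqrt{\Lambda\min\{\kappa,n\}}\Big\rfloor .
\]
For the construction, assume $k\ge2$. Then $k\theta\le1/32$, $k\le d/2$ and $\Lambda\le1/8$. Set
\[
\sigma=\frac\Lambda{4k^2},\qquad t=\frac1{k\theta},\qquad b=\sigma kt .
\]

Draw a uniformly random orthonormal system $v_1,\dots,v_k$, and write $x_l=\ip{v_l}x$. Let $P_j$ project onto the orthogonal complement of $v_1,\dots,v_j$. Let $W_j$ be the convex hull of the unit ball and the points $\pm v_l/\theta$ with $l\le j$. Define
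\[
u_j(x)=(\dist(x,W_j)-1)_+,\qquad u=u_k,\qquad c_l(x)=\frac{x_l-x_{l+1}}{8\theta}-1 .
\]
The wall $g_0$ and the links $g_1,\dots,g_{k-1}$ are
\[
g_0=\tfrac12u^2,\qquad g_l=\max_{\alpha,\gamma\ge0}\big\{\alpha u+\gamma c_l-\tfrac12(\alpha^2+\alpha\gamma+\gamma^2)\big\}.
\]
These functions are convex and nonnegative. Taking $\alpha=0$ shows $g_l\ge\frac12(c_l)_+^2$. If $c_l\le u/2$, the maximum is attained at $(\alpha,\gamma)=(u,0)$, and so $g_l=g_0$.

Independently, draw distinct indices $i_1,\dots,i_{k-1}$ uniformly from $\{1,\dots,n\}$. Put
\[
f_i^0(x)=\frac\sigma2\|x\|^2-bx_1+\begin{cases}g_l(x)&\text{if }i=i_l,\\ g_0(x)&\text{otherwise.}\end{cases}
\]
Let $f_i$ be the convolution of $f_i^0$ with the probability density proportional to $(1-\|w\|^2/\zeta^2)_+^3$, where $\zeta=\min\{\theta/8,\sqrt{bt/200}\}$. Write $f^0$ and $f$ for the two averages.

\begin{lem}\label{lem:inst}
The $f_i$ form an instance of the class in Theorem \ref{thm:lower}. Every $x$ with $x_k\le\theta\|x\|/2$ satisfies $f(x)-\min f>\Delta/10$.
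\end{lem}
\begin{proof}
The function $u$ is the distance to a compact convex set, so $g_0$ is $1$-smooth. Let $\omega$ be the support function of this set. Since $\alpha u(x)=\max_{\|p\|\le\alpha}\{\ip px-\omega(p)\}$, we have $g_l(x)=\Phi^*(x,c_l(x))$, where $\Phi^*$ is the convex conjugate of
\[
\Phi(p,\gamma)=\omega(p)+\tfrac14(\|p\|^2+\gamma^2)+\tfrac14(\|p\|+\gamma)^2,\qquad\gamma\ge0 .
\]
The function $\Phi$ is $\frac12$-strongly convex, so $\Phi^*$ is $2$-smooth. Thus $\nabla^2g_l\preceq2I+2\nabla c_l\nabla c_l^T$ almost everywhere. Also $\sum_l(v_l-v_{l+1})(v_l-v_{l+1})^T\preceq4I$. Therefore
\[
\sigma I\preceq\nabla^2f\preceq(\sigma+2+8\Lambda)I\preceq4I,\qquad4/\sigma\le\min\{\kappa,n\},
\]
and $f^0\le f\le f^0+2\zeta^2\le f^0+bt/100$. The gradient of the smoothing density has $L^1$ norm $\cO(d/\zeta)$, and each $f_i^0$ is $\cO(n)$-smooth. Hence $\Gamma=\cO(nd/\zeta)$. Since $bt\ge\sigma\ge4/n$, this is polynomial in $n$.

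The point $t\sum_lv_l$ lies in $W_k$, and every $c_l$ equals $-1$ there. So $\min f^0\le\sigma kt^2/2-bt=-bt/2$. Also $f^0(0)=0$.

For a lower bound, put $e=\sum_{l<k}(x_l-x_{l+1}-8\theta)_+$. The links contribute at least $\Lambda e^2/(2k)$ to $f^0(x)$. For every $l\le k$, we have $x_1\le x_l+8k\theta+e$. Since $8k\theta\le t/8$ and $\Lambda e^2/(2k)-be\ge-b^2k/(2\Lambda)=-bt/8$, it follows that
\[
f^0(x)\ge\frac\sigma2\|x\|^2-bx_l-\frac{bt}4\qquad\text{for every }l\le k .
\]
Some $l$ has $x_l\le\|x\|/\sqrt k$, which gives $\min f^0\ge-3bt/4$. Thus $\Delta\le0.76\,bt$, which is also polynomial in $n$. If $x_k\le\theta\|x\|/2\le\|x\|/(2\sqrt k)$, the same bound gives $f^0(x)\ge-3bt/8$. In that case $f(x)-\min f\ge0.115\,bt>\Delta/10$.
\end{proof}

The next lemma shows that the wall hides all later links, however far away the query is.

\begin{lem}\label{lem:hide}
Suppose that $|x_l|\le\theta\max\{\|P_jx\|,1\}$ for all $l>j$. Then $u(x)=u_j(x)$, and $g_l(x)=g_0(x)$ for $j<l<k$.
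\end{lem}
\begin{proof}
Let $y$ be the projection of $x$ onto $W_j\subseteq W_k$, and let $p=x-y$. If $\|p\|\le1$, then $u(x)=u_j(x)=0$. Assume $\|p\|>1$. The slice of $W_j$ through $y$ that is orthogonal to $v_1,\dots,v_j$ is a ball centered at $y-P_jy$. Hence $P_jp=\lambda P_jx$ for some $\lambda\in[0,1]$, and so $|p_l|\le\theta\|p\|$ for $l>j$. It follows that
\[
\ip p{\pm v_l/\theta}\le\|p\|\le\max_{w\in W_j}\ip pw=\ip py .
\]
Thus $y$ is also the projection of $x$ onto $W_k$, which proves $u(x)=u_j(x)$.

If $\|P_jx\|\ge1$, then $\|P_kx\|^2\ge(1-k\theta^2)\|P_jx\|^2\ge\|P_jx\|^2/4$. Also $u(x)\ge\|P_kx\|-2$. So in all cases $\max\{\|P_jx\|,1\}\le2u(x)+4$. For $j<l<k$, this gives $x_l-x_{l+1}\le4\theta u(x)+8\theta$, that is, $c_l(x)\le u(x)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
First we show $Q>n/4$. Let all components equal $\|x\|^2/2$, and add $\pm n\ip{e_1}x$ to one random component, with a random sign. An algorithm with $Q\le n/4$ misses this component with probability at least $3/4$. Its output is then independent of the sign, and has error at least $\Delta$ with conditional probability at least $1/2$. It therefore fails with probability at least $3/8>1/3$. If $k<2$, this already proves the theorem.

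Now let $k\ge2$, and suppose that $Q\le n(k-1)/16$. Run the algorithm against a simulated oracle that works in phases $j=1,\dots,k-1$. Phase $j$ ends with its first query to the index $i_j$. During this phase, the oracle builds the components as above, with two changes: it uses $u_j$ in place of $u$, and it uses the wall in place of every link $l>j$. We stop the simulation if phase $k-1$ ends.

Any point $x$ queried or returned in phase $j$ is determined by $v_1,\dots,v_j$, the random indices and the coins of the algorithm. Given these, each $v_l$ with $l>j$ is uniform on the unit sphere of a space of dimension at least $d/2$. The standard spherical cap bound gives
\[
\Pr(|x_l|>\theta\|P_jx\|/2)\le2e^{-d\theta^2/16}\le2n^{-6}.
\]
By a union bound, with probability at least $0.99$ all these points satisfy $|x_l|\le\theta\|P_jx\|/2$ for all $l>j$. On this event, the hypothesis of Lemma \ref{lem:hide} holds within distance $\theta/4\ge2\zeta$ of each query. The simulated and true components then agree near each query. So the two runs coincide, also when Hessians are returned.

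At the start of phase $j$, the index $i_j$ is uniform among at least $n/2$ candidates. The answers in this phase do not depend on $i_j$ until it is queried. The phase therefore ends within $n/8$ queries with probability at most $1/4$. To complete all phases within $Q$ queries, at least half of them must be this short. By Markov's inequality, this has probability at most $1/2$.

With probability at least $0.49$, the true run thus returns its output in a phase $j\le k-1$, and the output satisfies $\hat x_k\le\theta\|\hat x\|/2$. By Lemma \ref{lem:inst}, the algorithm then fails. Hence it fails with probability greater than $1/3$ on some fixed instance, a contradiction. We conclude that $Q>n(k-1)/16=\Omega\big(\sqrt{nd\min\{\kappa,n\}/\ln n}\big)$.
\end{proof}

\end{document}
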